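\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcounter{steps}[subsection]
\newcommand{\step}{\refstepcounter{steps}\medskip\noindent\emph{Step \arabic{steps}.} }
\numberwithin{equation}{subsection}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Tor}{\on{Tor}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Ex}{\mathcal{E}xt}
\newcommand{\Nilp}{\mathcal{N}ilp}
\newcommand{\CC}{\on{CC}}
\renewcommand{\SS}{\on{SS}}
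\newcommand{\Irr}{\on{Irr}}
\newcommand{\coeff}{\on{coeff}}
\newcommand{\tor}{\on{tor}}
\newcommand{\inj}{\on{inj}}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\ug}{\underline{\gamma}}

\begin{document}

\title{Characteristic cycles of spherical Eisenstein sheaves on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simple spherical Eisenstein sheaves on the stack of coherent
sheaves on a smooth projective curve are in bijection with the irreducible
components of the global nilpotent cone, and that their characteristic cycles
form a topological basis of the group of cycles on that cone. This settles a
conjecture that was known in genus at most one. The curve may have orbifold
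points, so the result also covers parabolic bundles.

The main step is a non-vanishing theorem for the Euler characteristics of
degenerate Whittaker coefficients of virtual Eisenstein sheaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What does a characteristic cycle remember?}

\subsubsection{Two examples}\label{sss:examples}

The characteristic cycle of a constructible complex records the Euler
characteristics of its stalks and nothing else. Usually this is far too little to
recover the complex. For instance, all rank one local systems on a curve $X$ have
the same cycle.

It does not help to consider only sheaves obtained from constant sheaves by proper
pushforward. The direct image of the constant sheaf along
$X\times X\to \on{Sym}^2X$ is $\bC\oplus\epsilon$, where $\epsilon$ has rank one
off the diagonal $\Delta$ and vanishes on it. The sheaves $\bC$, $\epsilon$ and
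$\bC_\Delta$ are simple perverse up to shift, and:
\[
\CC(\bC)=\CC(\epsilon)+\CC(\bC_\Delta).
\]

\subsubsection{Quivers}

Lusztig's sheaves on representation spaces of a quiver without loops \cite{Lus}
satisfy no relation of this kind. By Kashiwara--Saito \cite{KSa}, they are in
bijection with the components of the nilpotent variety, and their characteristic
cycles are unitriangular with respect to this bijection.

This paper proves the corresponding theorem for curves.

\subsection{The setting}

\subsubsection{Eisenstein sheaves}

Let $X$ be a smooth connected projective curve over $\bC$, possibly with orbifold
points. Let $\Coh_\alpha$ be the stack of coherent sheaves on $X$ of numerical
class $\alpha$; for an ordinary curve, a class is a rank and a degree. Let
$\one_\alpha$ be the constant sheaf on $\Coh_\alpha$.

For $\gamma_1+\dots+\gamma_m=\alpha$, the product
$\one_{\gamma_1}*\dots*\one_{\gamma_m}$ is the direct image of the constant sheaf
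from the stack of flags of subsheaves with subquotients of classes $\gamma_i$. The
simple perverse constituents of these products are the \emph{spherical Eisenstein
sheaves} of Schiffmann \cite{Sch}. We denote the set of them by $\sP_\alpha$. On
the locus of vector bundles, they are the constituents of Laumon's Eisenstein
series \cite{Lau90} for the trivial local system.

\subsubsection{The nilpotent cone}

The singular supports of these sheaves lie in the \emph{global nilpotent cone}
$\Nilp_\alpha\subset T^*\Coh_\alpha$. It parametrizes pairs $(M,\theta)$ with
$\theta:M\to M\otimes\Omega_X$ nilpotent. In positive rank it has infinitely many
components, so one has to complete both the Grothendieck group and the group of
cycles.

The problem we consider is recorded as an open conjecture in \cite[\S 1.3]{Hen1}:
\emph{the characteristic cycle map is an isomorphism between these completions.}
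As reported there, it was known for curves of genus at most one; see \cite{Hen2}
for elliptic curves.

\subsection{Statement of the results}

\subsubsection{}\label{sss:order}

For a component $Z$ of $\Nilp_\alpha$, let $\kappa_k(Z)$ be the pair (rank, degree)
of $\ker\theta^k$ at its generic point. We order such pairs lexicographically.
Write $Z'>Z$ if $\kappa_k(Z')\geq\kappa_k(Z)$ for every $k$, with strict
inequality for some $k$. We call a quasi-compact open substack \emph{bounded}.

\begin{introthm}\label{it:main}
Let $X$ and $\alpha$ be arbitrary.
\begin{enumerate}
\item There is a bijection $Z\mapsto F_Z$ from $\Irr(\Nilp_\alpha)$ to
$\sP_\alpha$ such that:
\[
\CC(F_Z)=[Z]+\sum_{Z'>Z}c_{Z,Z'}[Z'],\qquad c_{Z,Z'}\in\bZ^{\geq0}.
\]
\item Each bounded open of $\Coh_\alpha$ meets the supports of only finitely many
elements of $\sP_\alpha$.
\item The resulting map is an isomorphism:
\[
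\CC:\prod_{F\in\sP_\alpha}\bZ\cdot[F]\longrightarrow
\prod_{Z\in\Irr(\Nilp_\alpha)}\bZ\cdot[Z].
\]
\end{enumerate}
\end{introthm}

By (2), the source in (3) is the inverse limit of the Grothendieck groups of
spherical Eisenstein sheaves on bounded opens. So (3) is the conjecture.

\subsubsection{}

We attach to each $Z$ an explicit product $E_Z$ of constant sheaves, read off from
the filtration by the kernels of the powers of $\theta$.

\begin{introthm}\label{it:gen}
\begin{enumerate}
\item On a bounded open $U$, the complexes $E_Z$ for which $F_Z|_U\neq0$ form a
basis of the split Grothendieck group of sums of shifts of spherical Eisenstein
sheaves, as a module over $\bZ[v^{\pm1}]$ with $v$ the shift. In particular, the
constant sheaves generate this Hall algebra topologically.
\item The sheaf $F_Z$ is non-zero on the locus $\Bun_\alpha$ of vector bundles if
and only if $Z$ meets $T^*\Bun_\alpha$. The restrictions of these sheaves are
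exactly the simple constituents on $\Bun_\alpha$ of products of constant sheaves
of rank one classes.
\end{enumerate}
\end{introthm}

\begin{example}
Take bundles of rank two and degree $d$ on an ordinary curve. A non-zero nilpotent
Higgs field induces a map $M/\ker\theta\to\ker\theta\otimes\Omega_X$, which has
$m\geq0$ zeros with $m\equiv d \bmod 2$. The theorems say that Laumon's Eisenstein
series have one simple constituent for each such $m$, and one more, namely the
constant sheaf.
\end{example}

\subsection{Whittaker coefficients}

\subsubsection{The idea}

Our method comes from F{\ae}rgeman and Raskin \cite{FR}. They show that the Euler
characteristic of the Whittaker coefficient of a nilpotent sheaf is a multiplicity
in its characteristic cycle. They also show that this number controls the
coefficient, because the functor is exact. Information about singular support
thereby becomes a non-vanishing theorem.

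We use the same two-part mechanism to pass from coefficients back to cycles. We
define degenerate Whittaker coefficients $\coeff_j^L$, depending on a line bundle
$L$ and an integer $j$. Their stalkwise Euler characteristics depend only on the
characteristic cycle. We then prove:

\begin{introthm}\label{it:nonvan}
Let $x$ be a non-zero finite integral combination of elements of $\sP_\alpha$,
where $\alpha$ has rank $r>0$. For some $L$ and some $1\leq j\leq r$, the
coefficient $\coeff_j^L(x)$ has a stalk of non-zero Euler characteristic.
\end{introthm}

\subsubsection{}

Exactness is of no use here, since $x$ is virtual and its terms may cancel. In its
place we determine which simple sheaves can occur in a coefficient of an
Eisenstein sheaf. They are products of a mirabolic Springer sheaf with an
Eisenstein sheaf of smaller rank. This list is too short to contain a relation
like the one in \S\ref{sss:examples}.

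\subsection{Relation to earlier work}

\subsubsection{}

The components of $\Nilp_\alpha$ were described by Bozec \cite{Boz}, using the
stratification of Mozgovoy--Schiffmann \cite{MS}. A triangularity argument based
on that stratification appears in the work of Sala--Schiffmann \cite{SaS} on
cohomological Hall algebras. Our construction of the sheaves $F_Z$ in
\S\ref{s:nilp} follows these ideas. The new assertion is that there are no other
spherical Eisenstein sheaves, and that only finitely many are visible on a bounded
open.

\subsubsection{}

The iterated Fourier transform that we use is Laumon's \cite{Lau87,Lau90}, in the
form familiar from \cite{FGV}. It is a geometric version of the derivatives of
Bernstein--Zelevinsky \cite{BZ}, and Lemma \ref{l:rules} corresponds to their
Leibniz rule. The mirabolic Springer sheaves are those of
Finkelberg--Ginzburg--Travkin \cite{FGT}.

We borrow the strategy of \cite{FR} but none of its theorems, and we do not use
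the geometric Langlands equivalence. The Fourier expansion is special to general
linear groups, and we make no claim for other groups.

\subsection{Outline of the argument}

In \S\ref{s:eis}, we study how Eisenstein sheaves interact with torsion. In
\S\ref{s:nilp}, we construct the $F_Z$.

In \S\ref{s:coeff}, we define the coefficients and show that together they detect
classes in the Grothendieck group. In \S\ref{s:coeff-eis}, we compute the
coefficients of Eisenstein sheaves up to extensions and summands. In
\S\ref{s:springer}, we show that the mirabolic Springer sheaves are separated by
Euler characteristics. We combine these results in \S\ref{s:end}, by induction on
the rank.

\section{Notation}

\subsection{The curve}

\subsubsection{}

Throughout, $X$ is a connected smooth proper Deligne--Mumford curve over $\bC$
with trivial generic stabilizer, and $X^\circ$ is the complement of its orbifold
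points. We write $\Omega$ for its canonical bundle and omit the tensor sign for
twists by line bundles. Coherent sheaves on $X$ have $\Ext^2=0$ and satisfy Serre
duality $\Ext^1(A,B)^\vee=\Hom(B,A\Omega)$.

The \emph{class} $[M]$ of a coherent sheaf consists of its rank, its degree, and
the virtual representations of the stabilizer groups on its derived fibers at the
orbifold points. It is additive and locally constant in families. Non-zero torsion
sheaves have positive degree.

The stack $\Coh_\alpha$ is smooth, and its bounded opens are quotients of
quasi-projective varieties by general linear groups. For $\alpha$ of rank zero it
is of finite type, and we denote it by $\Tor_\alpha$. We omit the subscript for
the union over all classes.

\subsubsection{Boundedness}\label{sss:bounded}

The following constructions take bounded families of sheaves to bounded families:
extensions, torsion subsheaves and torsion-free quotients, subsheaves and
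quotients of a fixed class, and kernels of powers of Higgs fields.

If $U\subset\Coh_\alpha$ is bounded and $\alpha$ has rank $r$, there is a line
bundle $L$ such that every $M\in U$ has $\Ext^1(L,M)=0$ and contains
$L^{\oplus r}$. Any sufficiently negative $L$ will do.

\begin{lem}\label{l:connected}
The stack $\Coh_\alpha$ is connected or empty.
\end{lem}

\begin{proof}
Two sheaves of class $\alpha$ contain $L^{\oplus r}$ for a common $L$. Each
degenerates to the sum of $L^{\oplus r}$ and a torsion sheaf, so we may assume
$r=0$. A torsion sheaf degenerates to the sum of its composition factors. Ordinary
points move freely, and the sum of all the simple sheaves at one orbifold point is
a degeneration of the skyscraper at an ordinary point. Trade as many such complete
sets as possible for ordinary points. The class then determines the simple
summands left at the orbifold points and the number of ordinary points.
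\end{proof}

\subsubsection{}

We write $\Ex(A,B)$ for the stack of extensions of $A$ by $B$. As $A$ and $B$
vary, these form a vector bundle stack. Over a bounded open of the base, it has
the form $V^1/V^0$ for a map of vector bundles $V^0\to V^1$.

\subsection{Constructible sheaves}

\subsubsection{}

A \emph{complex} is a complex of sheaves of $\bC$-vector spaces in the classical
topology, bounded and algebraically constructible on each bounded open. Its
\emph{constituents} are the composition factors of its perverse cohomology
sheaves.

We describe functors by formulas at points, writing $\int$ for compactly supported
direct image. We write $\approx$ for an isomorphism up to a shift that is constant
on connected components.

\subsubsection{Grothendieck groups}\label{sss:K0}

For $Y$ of finite type, $K_0(Y)$ is the Grothendieck group of complexes. It is
free on the simple perverse sheaves. We use three standard facts.
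\begin{enumerate}
\item[(K1)] A class vanishes if its restrictions to the strata of a finite
stratification vanish.
\item[(K2)] Pullback along a smooth surjection with connected fibers is injective
on $K_0$, because up to shift it takes distinct simple objects to distinct simple
objects \cite[\S\S4.2.5--4.2.6]{BBD}.
\item[(K3)] External products of simple perverse sheaves are simple.
\end{enumerate}

For a complex or a class $x$, let $\chi_x$ be the function that records the Euler
characteristics of its stalks. By Kashiwara's index theorem \cite[\S9.7]{KS}, on
an open subset of a smooth stack, $\chi_x$ vanishes if and only if $\CC(x)$ does.
We normalize $\CC$ to be effective on perverse sheaves.

\subsubsection{Generation}\label{sss:gen}

For a collection $\sG$ of complexes, $\langle\sG\rangle$ denotes the complexes
whose restriction to each bounded open is obtained from restrictions of objects of
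$\sG$ by finitely many shifts, cones and direct summands.

Every functor $T$ below is triangulated, and its output on a bounded open depends
only on its input on some bounded open. Hence $T(\sG)\subset\langle\sG'\rangle$
implies $T\langle\sG\rangle\subset\langle\sG'\rangle$. Likewise, membership in
$\langle\sG\rangle$ can be checked on the extensions by zero from the strata of a
locally finite stratification.

\part{Eisenstein sheaves and the nilpotent cone}

\section{Eisenstein sheaves and torsion}\label{s:eis}

This section contains the elementary properties of Eisenstein sheaves that we
need. The most important is the description of rank one in Lemma
\ref{l:rank-one}.

\subsection{Induction}

For complexes $A$ and $B$, each supported on a single class, set:
\[
(A*B)(M)=\int_{N\subset M}A(N)\otimes B(M/N).
\]
This product is associative, and its unit is $\one_0$.

For $\ug=(\gamma_1,\dots,\gamma_m)$, let $\Fl_{\ug}$ be the stack of flags
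$0=N_0\subset\dots\subset N_m=M$ with $[N_k/N_{k-1}]=\gamma_k$. It is a tower of
vector bundle stacks over $\prod\Coh_{\gamma_k}$, so it is smooth and connected.
The map $p:\Fl_{\ug}\to\Coh$ is representable and proper, and
$\one_{\gamma_1}*\dots*\one_{\gamma_m}=p_*\bC$. By the decomposition theorem, this
complex is a sum of shifts of simple perverse sheaves on each bounded open.

A \emph{monomial} is such a product in which every $\gamma_k$ has rank at most
one. Let $\sS=\langle\text{monomials}\rangle$. It is closed under $*$.

\begin{lem}\label{l:const}
Each $\one_\alpha$ lies in $\sS$. If $\alpha$ has positive rank, then on bounded
opens $\one_\alpha$ is a summand of a product of constant sheaves of rank one
classes.
\end{lem}

\begin{proof}
Rank zero is clear. For rank $r>0$, choose $L$ as in \S\ref{sss:bounded} for a
non-empty bounded open, and take $\ug=([L],\dots,[L],\alpha-(r-1)[L])$. The image
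of $p$ is closed and contains this open, so $p$ is surjective by Lemma
\ref{l:connected}. The constant sheaf is a summand of its direct image along a
proper surjection of smooth connected stacks.
\end{proof}

Therefore $\sP$ is the set of constituents of monomials, and $\sS$ consists of the
complexes with all constituents in $\sP$. We let $\sS^{\tor}\subset\sS$ denote the
complexes supported on a class of rank zero.

\subsection{The torsion stratification}\label{ss:torsion}

Stratify $\Coh$ by the class $\tau$ of the torsion subsheaf. The stratum is a
gerbe over $\Tor_\tau\times\Bun$, whose fiber at $(T,B)$ is the classifying stack
of the vector group $\Hom(B,T)$. So complexes on the stratum are identified with
complexes on $\Tor_\tau\times\Bun$ by:
\[
(r_\tau K)(T,B)=K(T\oplus B).
\]
Let $\jmath:\Bun\to\Coh$ be the open embedding. For $t$ supported on $\Tor_\tau$,
the complex $t*h$ is supported on the stratum $\tau$ and on strata of larger
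degree, and $r_\tau(t*h)=t\boxtimes\jmath^*h$. Its restriction to the stratum
$\tau$, extended by zero, is $t*\jmath_!\jmath^*h$.

\begin{lem}\label{l:torsion}
Let $K\in\sS$.
\begin{enumerate}
\item We have
$r_\tau K\in\langle t\boxtimes\jmath^*h: t\in\sS^{\tor},\,h\in\sS\rangle$.
\item We have $\jmath_!\jmath^*K\in\sS$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may take $K$ to be a monomial. A flag $N_\bullet$ in $T\oplus B$
induces a flag $T_k=N_k\cap T$ in $T$ and an image flag $B_k$ in $B$. Stratify the
stack of flags by the classes of the $T_k$.

Given $T_\bullet$ and $B_\bullet$, the flag $N_\bullet$ is the same as a system of
maps $\varphi_k:B_k\to T/T_k$ such that $\varphi_k$ lifts $\varphi_{k+1}|_{B_k}$.
The sheaf $B_k$ is locally free. So for given $\varphi_{k+1}$, the choices of
$\varphi_k$ form a torsor under $\Hom(B_k,T_{k+1}/T_k)$, whose dimension depends
only on the classes. Each stratum is therefore a tower of affine bundles over the
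product of a stack of flags in $T$ and a stack of flags in $B$. It contributes a
shift of an external product of monomials.

For (2), fix a bounded open $U$. We show that over $U$, the complex
$t*\jmath_!\jmath^*h$ is generated by monomials whenever $t\in\sS^{\tor}$ and
$h\in\sS$. Use descending induction on the degree of the class $\tau$ of $t$; for
large degree the complex vanishes on $U$. The cone of
$t*\jmath_!\jmath^*h\to t*h$ is the part of $t*h\in\sS$ lying on strata of larger
degree. By (1), it is generated by complexes covered by the inductive hypothesis.
This completes the induction, and the case $t=\one_0$ gives (2).
\end{proof}

\subsection{Rank one}

\begin{lem}\label{l:rank-one}
Every $K\in\sS$ supported on a class of rank one lies in:
\[
\langle t*\one_\gamma: t\in\sS^{\tor},\ \gamma\text{ of rank one}\rangle.
\]
\end{lem}

\begin{proof}
Tensoring identifies the flags in a line bundle with flags in $\sO_X$. So the
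restriction of a monomial to a stack of line bundles is a sum of shifts of the
constant sheaf.

It suffices to treat $F\in\sP_\alpha$ with $\alpha$ of rank one. Let $\tau$ be the
torsion class at the generic point of its support. That support lies in the closed
substack of sheaves admitting a subsheaf of class $\tau$, and the stratum $\tau$
is open in this substack. Hence $r_\tau F$ is simple up to shift. By Lemma
\ref{l:torsion} and the first paragraph, $r_\tau F\approx t\boxtimes\bC$ for some
$t\in\sP_\tau$.

The complex $t*\one_{\alpha-\tau}$ is supported on the same closed substack and
has the same restriction to the stratum, up to shift. So $F$ is one of its
constituents. As $t$ is a summand of a shifted monomial, $t*\one_{\alpha-\tau}$ is
semisimple on bounded opens. Thus $F$ is a summand of a shift of it there.
\end{proof}

\section{One Eisenstein sheaf for each component}\label{s:nilp}

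In this section, we construct the sheaves $F_Z$. We include the geometry from
\cite{MS,Boz} with proofs, since we need it in the presence of orbifold points.

\subsection{Statement of the result}

Let $Z$ be a component of $\Nilp_\alpha$. Let $\gamma_1,\dots,\gamma_m$ be the
classes of the non-zero subquotients $\ker\theta^k/\ker\theta^{k-1}$ at its
generic point, and set $E_Z=\one_{\gamma_1}*\dots*\one_{\gamma_m}$.

\begin{prop}\label{p:triang}
The cone $\Nilp_\alpha$ is Lagrangian and contains the singular support of every
element of $\sP_\alpha$. For each component $Z$:
\begin{enumerate}
\item Every component of $\SS(E_Z)$ other than $Z$ is greater than $Z$.
\item Exactly one constituent $F_Z$ of $E_Z$ has $Z$ in its singular support. It
occurs once in $E_Z$, and $Z$ has multiplicity one in $\CC(F_Z)$.
\end{enumerate}
\end{prop}

In particular, $Z$ is the least component of $\SS(F_Z)$, so the sheaves $F_Z$ are
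pairwise distinct.

\subsection{The kernel stratification}

\subsubsection{}

Let $\widetilde\Lambda_{\ug}$ be the stack of pairs $(N_\bullet,\theta)$ with
$N_\bullet\in\Fl_{\ug}$ and $\theta(N_k)\subset N_{k-1}\Omega$ for all $k$. By
Serre duality, it is the stack of covectors on $\Coh$ killed by the differential
of $p$. It is proper over $T^*\Coh$, and its image is isotropic and contains
$\SS(p_*\bC)$ \cite[Proposition 5.4.4]{KS}.

Let $\Lambda_{\ug}\subset\widetilde\Lambda_{\ug}$ be the open substack on which
$\theta$ induces injections $N_{k+1}/N_k\to(N_k/N_{k-1})\Omega$ for all $k\geq1$.
Equivalently, $N_k=\ker\theta^k$ for all $k$. As $\ug$ runs over sequences of
non-zero classes, the images of these substacks partition $\Nilp$, and the
partition is locally finite.

\begin{lem}\label{l:strata}
The stack $\Lambda_{\ug}$ is empty, or else smooth and connected.
\end{lem}

\begin{proof}
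We induct on $m$, the case $m=1$ being Lemma \ref{l:connected}. Put
$\overline M=M/N_1$, and let $\overline\theta$ be its induced Higgs field, with
kernel $A=N_2/N_1$. Consider the map:
\[
\Lambda_{\ug}\longrightarrow
\Lambda_{(\gamma_2,\dots,\gamma_m)}\times\Coh_{\gamma_1-\gamma_2\Omega^{-1}}
\]
that remembers $(\overline M,\overline\theta)$ and the cokernel $Q$ of
$A\Omega^{-1}\to N_1$. We show that it is a tower of torsors under vector bundle
stacks.

The first step in the tower is the choice of $N_1\in\Ex(Q,A\Omega^{-1})$. It
remains to choose $M\in\Ex(\overline M,N_1)$ and a lift to $M$ of
$\overline\theta:\overline M\Omega^{-1}\to\overline M$ that is the given map on
$A\Omega^{-1}$. Let $I\subset\overline M$ be the image of $\overline\theta$. Push
out the extension $\overline M\Omega^{-1}$ of $I$ along $A\Omega^{-1}\to N_1$ to
obtain $e\in\Ex(I,N_1)$. A lift is the same as an isomorphism between $e$ and the
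restriction of the extension $M$ to $I$. So the remaining choices form a fiber of
$\Ex(\overline M,N_1)\to\Ex(I,N_1)$. Since $\Ext^2=0$, this fiber is a torsor
under $\Ex(\overline M/I,N_1)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:triang}}

\step Let $(M,\theta)$ come from a point of $\Lambda_{\ug}$. Any family of flags
in the fiber of $\widetilde\Lambda_{\ug}$ over $(M,\theta)$ has
$N_k\subset\ker\theta^k$. The classes agree, so these inclusions are equalities.
The fiber is thus one reduced point. By properness,
$\widetilde\Lambda_{\ug}\to T^*\Coh$ is a closed embedding over a neighborhood of
$(M,\theta)$.

Work on a smooth chart $S\to\Coh_\alpha$, and write $\Fl_S$ for the base change of
$\Fl_{\ug}$. There, $\widetilde\Lambda_{\ug}$ is cut out in $\Fl_S\times_ST^*S$ by
$\dim\Fl_S$ equations. So its dimension is everywhere at least $\dim S$. By
isotropy and Lemma \ref{l:strata}, each non-empty $\Lambda_{\ug}$ is a smooth
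connected Lagrangian.

It follows that $\Nilp_\alpha$ is Lagrangian and that its components are the
closures of the non-empty $\Lambda_{\ug}$. The singular support of any product of
constant sheaves lies in $\Nilp_\alpha$, so it is a union of components.

\step Let $Z$ correspond to $\ug$, and let $Z'\subset\SS(E_Z)$ be a component. A
generic point of $Z'$ admits a flag of type $\ug$ with $N_k\subset\ker\theta^k$.
Hence $\kappa_k(Z')\geq\kappa_k(Z)$ for all $k$. If equality always holds, then
$N_k=\ker\theta^k$ for all $k$, and $Z'=Z$. This proves (1).

\step Take a generic point $(y,\xi)$ of $Z$ on the chart $S$. Choose a holomorphic
function $f$ near $y$ such that $f(y)=0$ and the graph of $df$ meets $Z$
transversally at $(y,\xi)$. For a perverse sheaf with nilpotent singular support,
the stalk at $y$ of the vanishing cycles of $f$ has total dimension equal to the
multiplicity of $Z$ in its characteristic cycle.

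The critical scheme of $f\circ p$ is the preimage of the graph of $df$ in
$\widetilde\Lambda_{\ug}$. By Step 1, it has one point over $y$, and that point is
reduced. So $f\circ p$ has a single critical point over $y$, which is
non-degenerate. Vanishing cycles commute with proper direct image, so those of
$E_Z$ at $y$ have total dimension one. As $E_Z$ is a sum of shifts of simple
perverse sheaves near $y$, this proves (2).\qed

\part{Non-vanishing of Whittaker coefficients}

\section{Coefficient functors}\label{s:coeff}

In this section, we set up Laumon's Fourier expansion. Nothing here is specific to
Eisenstein sheaves.

\subsection{Sheaves with a section}

\subsubsection{}

For a line bundle $L$, let $\sY(L)$ be the stack of pairs $(M,s)$ with
$s:L\to M$. Let $\pi:\sY(L)\to\Coh$ be the projection. We write $\delta A$ for the
direct image of a complex $A$ along the zero section.

Let $\sY^{\inj}(L)$ be the open substack where $s$ is injective. Its closed
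complement $\sY^{\tor}(L)$ is the locus where $s$ lands in the torsion subsheaf.
For a complex $K$, we write $K^{\inj}$ and $K^{\tor}$ for its restrictions to
these two loci, extended by zero. There is a triangle
$K^{\inj}\to K\to K^{\tor}$.

All complexes on $\sY(L)$ that we consider are \emph{monodromic}: their cohomology
sheaves are locally constant under rescaling of $s$. This property is inherited by
constituents.

\subsubsection{}\label{sss:bimodule}

Complexes on $\Coh$ act on both sides of complexes on $\sY(L)$:
\begin{align*}
(A*K)(M,s)&=\int_{N\subset M}A(N)\otimes K(M/N,\,s\bmod N),\\
(K*A)(M,s)&=\int_{s(L)\subset N\subset M}K(N,s)\otimes A(M/N).
\end{align*}
The two actions are associative and commute with each other. Directly from the
definitions:
\begin{equation}\label{eq:ident}
\pi^*(A*B)=A*\pi^*B,\qquad
A*\delta B=\pi^*A*B,\qquad
\delta A*B=\delta(A*B).
\end{equation}

\subsection{The Fourier transform}

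\subsubsection{}

The map $(M,s)\mapsto M'=M/s(L)$ identifies $\sY^{\inj}(L)$ with the vector bundle
stack over $\Coh$ with fibers $\Ex(M',L)$. Rescaling $s$ corresponds to rescaling
the extension inversely. Serre duality gives a perfect pairing
$\langle e,s'\rangle$ between $\Ext^1(M',L)$ and $\Hom(L\Omega^{-1},M')$.

For $K$ on $\sY(L)$, define a complex $\Phi K$ on $\sY(L\Omega^{-1})$ by:
\begin{equation}\label{eq:fourier}
(\Phi K)(M',s')=\int_{e\in\Ex(M',L),\ \on{Re}\langle e,s'\rangle\leq0}K(e).
\end{equation}
It depends only on $K^{\inj}$.

\subsubsection{}\label{sss:fourier-facts}

The Fourier--Sato transform on a complex vector bundle is an equivalence on
monodromic algebraically constructible complexes; see \cite[\S3.7, \S10.3]{KS} and
\cite{Bry}. Over a bounded open $V\subset\Coh$, present $\Ex(-,L)$ as $V^1/V^0$.
Then $\sY(L\Omega^{-1})$ is the kernel of $(V^1)^\vee\to(V^0)^\vee$. The transform
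on $V^1$ takes complexes pulled back from $V^1/V^0$ to complexes supported on this
kernel, and it agrees with \eqref{eq:fourier} up to shift. We obtain the first of
the following facts, and the second is clear from \eqref{eq:fourier}.
\begin{enumerate}
\item[(F1)] If $\Phi x$ vanishes in $K_0(\pi^{-1}V)$, then $x$ vanishes in the
Grothendieck group of the stack of extensions of sheaves in $V$ by $L$.
\item[(F2)] If $\chi_x$ vanishes at all extensions of $M'$ by $L$, then
$\chi_{\Phi x}(M',s')=0$ for all $s'$.
\end{enumerate}

\begin{lem}\label{l:rules}
We have:
\begin{enumerate}
\item $\Phi(\pi^*\one_\gamma)\approx\delta\one_{\gamma-[L]}$.
\item $\Phi(K*A)\approx\Phi(K)*A$.
\item $\Phi(A*K^{\inj})\approx A*\Phi(K)$.
\item $\Phi(t*K)\approx t*\Phi(K)$ if $t$ is supported on torsion sheaves.
\end{enumerate}
\end{lem}

\begin{proof}
A closed half-space has no compactly supported cohomology. This proves (1).

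For (2), subsheaves of $M$ containing $L$ correspond to subsheaves $N'\subset M'$.
The integrand is pulled back along $\Ex(M',L)\to\Ex(N',L)$, whose fibers are
torsors under $\Ex(M'/N',L)$. On each fiber, $\langle e,s'\rangle$ is an affine
function with linear part $s'\bmod N'$. The integral over the fiber vanishes
unless $s'$ lands in $N'$. If it does, the function descends to $\Ex(N',L)$, and
the integral over the fiber is a shift.

For (3), only subsheaves $N\subset M$ with $N\cap L=0$ contribute. Such a pair
$(M,N)$ is the same as a subsheaf $N\subset M'$ together with
$\overline e\in\Ex(M'/N,L)$. Here $M/N$ is the extension $\overline e$, and $M$ is
its pullback $e$ to $M'$. We have
$\langle e,s'\rangle=\langle\overline e,s'\bmod N\rangle$, so the claim follows by
base change.

For (4), if $N$ is torsion and $s$ is injective, then $s\bmod N$ is injective. So
$t*K$ and $t*K^{\inj}$ agree on $\sY^{\inj}(L)$, and (3) applies.
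\end{proof}

\subsection{Fourier expansion}

Put $L_j=L\Omega^{-j}$. For a complex $K$ on $\Coh$, we define the following
complex on $\sY^{\tor}(L_j)$:
\[
\coeff_j^L(K)=(\Phi^j\pi^*K)^{\tor}.
\]
Its stalk at $(M'',s)$ is an iterated integral of $K$ over the sheaves filtered
with subquotients $L_0,\dots,L_{j-1},M''$. When $M''=0$, this is the Betti form of
the usual Whittaker integral for $GL_j$.

\begin{prop}\label{p:expansion}
Let $U\subset\Coh_\alpha$ be bounded, with $\alpha$ of rank $r>0$. There are a
line bundle $L$ and bounded opens $V_1,\dots,V_r$ of $\Coh$, with $V_j$ of rank
$r-j$, that have the following property. Let $x$ be a finite integral combination
of complexes on $\Coh_\alpha$. If the class of $\coeff_j^L(x)$ vanishes over $V_j$
for every $1\leq j\leq r$, then $x$ vanishes in $K_0(U)$.
\end{prop}

\begin{proof}
Choose $L$ as in \S\ref{sss:bounded}. Put $V_0=U$, and let $V_{j+1}$ be a bounded
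open containing the cokernels of all injections from $L_j$ to sheaves in $V_j$.
Put $x_j=\Phi^j\pi^*x$.

In rank zero no section is injective, so $x_r$ vanishes over $V_r$ by hypothesis.
Suppose that $x_{j+1}$ vanishes over $V_{j+1}$. By (F1), $x_j$ vanishes on the
part of $\sY^{\inj}(L_j)$ with $M\in V_j$. If $j\geq1$, the hypothesis and (K1)
then show that $x_j$ vanishes over $V_j$.

By descending induction, $\pi^*x$ vanishes on the stack of injections $L\to M$
with $M\in U$. This stack is open in a vector bundle over $U$ and meets every
fiber. We conclude by (K2).
\end{proof}

\section{Coefficients of Eisenstein sheaves}\label{s:coeff-eis}

In this section, we restrict the shape of the coefficients of objects of $\sS$.

\subsection{Statement of the result}

Define a class of complexes supported on $\sY^{\tor}(L)$ by:
\[
\sC(L)=\langle t*\delta h: t\in\sS^{\tor},\ h\in\sS\rangle.
\]
A generator integrates $t(N)\otimes h(M/N)$ over the torsion subsheaves $N$ that
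contain the image of $s$. By \eqref{eq:ident}, the class $\sC(L)$ is stable under
the left action of $\sS^{\tor}$ and the right action of $\sS$.

\begin{thm}\label{t:coeff}
For $K\in\sS$ and $j\geq0$, we have $\coeff_j^L(K)\in\sC(L_j)$.
\end{thm}

\subsection{Adding one factor}

\begin{lem}\label{l:factor}
Let $K\in\sC(L)$, and let $\gamma$ have rank at most one. Then:
\begin{enumerate}
\item $\Phi(\one_\gamma*K)\in\sC(L\Omega^{-1})$.
\item $(\one_\gamma*K)^{\tor}\in\sC(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma$ has rank zero, then $\one_\gamma*K\in\sC(L)$, and $\Phi$ kills it. So
let $\gamma$ have rank one.

We may take $K=t*\delta h$. By \eqref{eq:ident}, we have
$\one_\gamma*K=\pi^*(\one_\gamma*t)*h$. Apply Lemma \ref{l:rank-one} to
$\one_\gamma*t$. It reduces us to proving both assertions with $\one_\gamma*K$
replaced by:
\[
K'=t'*\pi^*\one_{\gamma'}*h,
\]
where $t'\in\sS^{\tor}$ and $\gamma'$ has rank one.

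Parts (1), (2) and (4) of Lemma \ref{l:rules} give
$\Phi K'\approx t'*\delta(\one_{\gamma'-[L]}*h)$. This proves (1).

Whether a section lands in the torsion subsheaf is unaffected by enlarging the
sheaf or by dividing it by a torsion subsheaf. Hence:
\[
(K')^{\tor}=t'*(\pi^*\one_{\gamma'})^{\tor}*h.
\]
Stratify $\sY^{\tor}(L)$ by the torsion class $\tau$. The stratum $\tau$
contributes $\one_\tau*\delta(\jmath_!\jmath^*\one_{\gamma'-\tau})$ to
$(\pi^*\one_{\gamma'})^{\tor}$. This lies in $\sC(L)$ by Lemma \ref{l:torsion}(2),
which proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{t:coeff}}

We may assume that $K$ is a monomial, and we induct on its length. For $K=\one_0$,
we have $\pi^*K=\delta\one_0$ and $\Phi\pi^*K=0$, so the claim holds.

Now let $K=\one_\gamma*K'$, and put $K'_j=\Phi^j\pi^*K'$. By induction,
$(K'_j)^{\tor}\in\sC(L_j)$ for all $j$.

\step We claim that for each $j\geq0$ there is a triangle:
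\begin{equation}\label{eq:triangle}
(\one_\gamma*K'_j)[n_j]\longrightarrow\Phi^j\pi^*K\longrightarrow C_j
\end{equation}
with $n_j\in\bZ$ and $C_j\in\sC(L_j)$. For $j=0$, take $C_0=0$ and use
\eqref{eq:ident}.

Assume the claim for $j$. Since $C_j$ is supported on $\sY^{\tor}$, we have
$\Phi C_j=0$. So $\Phi^{j+1}\pi^*K\approx\Phi(\one_\gamma*K'_j)$. Consider the
triangle:
\[
\Phi(\one_\gamma*(K'_j)^{\inj})\longrightarrow\Phi(\one_\gamma*K'_j)
\longrightarrow\Phi(\one_\gamma*(K'_j)^{\tor}).
\]
The first term is a shift of $\one_\gamma*K'_{j+1}$ by Lemma \ref{l:rules}(3). The
last lies in $\sC(L_{j+1})$ by Lemma \ref{l:factor}(1). This proves the claim for
$j+1$.

\step If $s$ is not injective, then neither is $s\bmod N$. Therefore:
\[
(\one_\gamma*K'_j)^{\tor}=(\one_\gamma*(K'_j)^{\tor})^{\tor}.
\]
This lies in $\sC(L_j)$ by Lemma \ref{l:factor}(2). Restricting
\eqref{eq:triangle} to $\sY^{\tor}(L_j)$ now proves the theorem.\qed

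\section{Mirabolic Springer sheaves}\label{s:springer}

In this section, we treat the torsion factors of the complexes in $\sC(L)$.

\subsection{Statement of the result}

Fix $L$. Let $\sZ_\tau\subset\sY(L)$ be the stack of pairs $(T,s)$ with $T$ torsion
of class $\tau$. Let $\sZ_d^\circ$ be the stack of pairs $(T,s)$ with $T$ of length
$d$ and supported on $X^\circ$.

\begin{prop}\label{p:springer}
For each $d$, there is a finite set $\sR_d$ of simple perverse sheaves on
$\sZ^\circ_d$. For each $\tau$, there are finitely many maps
$\zeta:\sZ_d^\circ\to\sZ_\tau$, where $d$ depends on $\zeta$. They can be chosen
so that:
\begin{enumerate}
\item The functions $\chi_R$ for $R\in\sR_d$ are linearly independent.
\item For $t,t'\in\sS^{\tor}$, we have
$\zeta^*(t*\delta t')\in\langle\sR_d\rangle$.
\item For $W$ of finite type, a class in $K_0(\sZ_\tau\times W)$ vanishes if its
pullbacks along all the maps $\zeta\times\on{id}$ vanish.
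\end{enumerate}
\end{prop}

When $X$ has no orbifold points, the only map $\zeta$ is the identity.

\subsection{Ordinary points}

\subsubsection{The sheaves}

For $a+b=d$, let $\widetilde\sZ_{a,b}$ parametrize $(T,s)\in\sZ_d^\circ$ together
with a complete flag $T_\bullet$ such that $s$ lands in $T_a$. Let $P_{a,b}$ be the
direct image of the constant sheaf along
$q:\widetilde\sZ_{a,b}\to\sZ_d^\circ$.

We recall why $q$ is small over its image, cf.\ \cite{FGT}. \'Etale locally,
$\sZ_d^\circ$ is $(\mathfrak{gl}_d\times\bC^d)/GL_d$. Before dividing by $GL_d$,
the source of $q$ is smooth of dimension $d^2+a$. In its fiber square over the
target, the locus where the two flags $T_\bullet,T'_\bullet$ have a given relative
position is irreducible of dimension $d^2+\dim(T_a\cap T'_a)$. This is at most
$d^2+a$, with equality only when $T_a=T'_a$. In that case, the locus meets the
open set where $T$ has $d$ distinct points of support and $s$ generates $T_a$.
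Over that part of its image, $q$ is a covering with group $S_a\times S_b$. So $q$
is small.

Consequently, $S_a\times S_b$ acts on $P_{a,b}$, and:
\[
P_{a,b}\approx\bigoplus_{\rho,\sigma}(\rho\boxtimes\sigma)\otimes R_{\rho,\sigma}.
\]
Here $\rho$ and $\sigma$ run over the irreducible representations of $S_a$ and
$S_b$, and each $R_{\rho,\sigma}$ is simple perverse. We let $\sR_d$ consist of the
$R_{\rho,\sigma}$ for all $a+b=d$.

\subsubsection{Proof of (1)}

Over the open substack where $T$ is cyclic, a complete flag is an ordering of the
points of the support, counted with multiplicity. There $q$ is finite, and
$S_a\times S_b$ acts by permuting the ordering.

Let $C$ and $C'$ be disjoint effective divisors on $X^\circ$ of total degree $d$.
Consider the point $y=(\sO_C\oplus\sO_{C'},s)$, where $s$ generates the first
summand and is zero in the second. If $\deg C>a$, then $q^{-1}(y)$ is empty. If
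$\deg C=a$, then $q^{-1}(y)$ is $S_a/S_C\times S_b/S_{C'}$, where $S_C$ and
$S_{C'}$ are the Young subgroups given by the multiplicities of the divisors. In
the second case:
\[
\chi_{R_{\rho,\sigma}}(y)=\pm\dim\rho^{S_C}\cdot\dim\sigma^{S_{C'}},
\]
with a sign depending only on $a$ and $d$.

Given a non-trivial linear relation among these functions, let $a$ be the largest
value that occurs in it. Evaluate the relation at the points $y$ with $\deg C=a$.
All pairs of Young subgroups arise in this way, and the Kostka matrices
$(\dim\rho^{S_C})$ and $(\dim\sigma^{S_{C'}})$ are invertible. So all coefficients
with this value of $a$ vanish, a contradiction.

\subsection{Orbifold points}

\subsubsection{The maps $\zeta$, and proof of (3)}

A pair $(T,s)$ is the direct sum of a pair $z$ supported at the orbifold points and
a pair supported on $X^\circ$.

For given $\tau$, there are finitely many possibilities for $z$ up to isomorphism.
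Indeed, its underlying sheaf is a direct sum of uniserial sheaves $T_i$, for which
there are finitely many choices. Each $\Hom(L,T_i)$ is a cyclic module over the
truncated polynomial ring $\on{End}(T_i)$, so it has finitely many orbits under
$\on{Aut}(T_i)$. Moreover, $\on{Aut}(z)$ is open in the affine space of
endomorphisms that fix the section, so it is connected.

The isomorphism class of $z$ therefore defines a finite stratification of
$\sZ_\tau$, with reduced strata $B\!\on{Aut}(z)\times\sZ^\circ_d$. Let $\zeta$ be
the map given by direct sum with $z$. Then (3) follows from (K1) and (K2).

\subsubsection{Proof of (2)}

We may assume that $t$ and $t'$ are monomials. Then $t*\delta t'$ is the direct
image of the constant sheaf from a stack of flags in which $s$ lands in a
prescribed step.

A flag in a direct sum of two sheaves with disjoint supports is a pair of flags.
So after pullback by $\zeta$, this stack is a disjoint union of products. In each
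product, one factor is a fixed projective scheme. The other is the smooth stack of
partial flags of some type on $X^\circ$, with $s$ in a prescribed step, say of
length $a$. The stack $\widetilde\sZ_{a,b}$ maps properly onto the second factor.
Hence the direct image of the constant sheaf from that factor is a summand of
$P_{a,b}$. This proves (2).\qed

\section{Proofs of the main theorems}\label{s:end}

We now show that characteristic cycles detect virtual Eisenstein sheaves,
uniformly on bounded opens. The theorems of the introduction follow from this and
Proposition \ref{p:triang}.

\subsection{Detection by characteristic cycles}

\begin{thm}\label{t:detect}
Let $U\subset\Coh_\alpha$ be bounded. There is a bounded open $U'\supset U$ such
that every $x\in\bZ[\sP_\alpha]$ with $\chi_x|_{U'}=0$ vanishes in $K_0(U)$. If
$U\subset\Bun_\alpha$, then $U'$ can be chosen inside $\Bun_\alpha$.
\end{thm}

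Note that $x$ vanishes in $K_0(U)$ exactly when no simple sheaf whose support
meets $U$ occurs in $x$.

\begin{proof}
We induct on the rank $r$ of $\alpha$.

\step The last assertion follows from the first for the same $\alpha$. Indeed,
let $U\subset\Bun_\alpha$, take $U'$ from the first assertion, and suppose that
$\chi_x$ vanishes on $U'\cap\Bun_\alpha$. By Lemma \ref{l:torsion}(2), the class
of $\jmath_!\jmath^*x$ on $U'$ is the restriction of some
$x'\in\bZ[\sP_\alpha]$. We have $\chi_{x'}|_{U'}=0$, and $x'$ agrees with $x$ on
$U$.

\step Suppose $r=0$, and take $U'=\Tor_\alpha$. Apply Proposition
\ref{p:springer} to $\delta x=\one_0*\delta x$. Each $\zeta^*\delta x$ is a
combination of elements of $\sR_d$ with vanishing Euler characteristics, so it is
zero. Hence $\delta x=0$, and $x=0$.

\step\label{st:coeff} Suppose $r>0$. Take $L$ and $V_1,\dots,V_r$ from Proposition
\ref{p:expansion}, and fix $1\leq j\leq r$. We construct a bounded open $V_j'$
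with the following property: if the Euler characteristics of $\coeff^L_j(x)$
vanish over $V_j'$, then its class vanishes over $V_j$.

Only finitely many torsion classes $\tau$ occur in $V_j$. For each of them, the
torsion-free quotients lie in a bounded open $W\subset\Bun_\beta$, where $\beta$
has rank $r-j<r$. The inductive hypothesis attaches to $W$ a bounded open
$W'\subset\Bun_\beta$. Let $V'_j$ be a bounded open containing all sheaves
$T\oplus B$ with $T\in\Tor_\tau$ and $B\in W'$, for each of these $\tau$.

Consider the pullback along:
\[
\sZ_\tau\times\Bun_\beta\longrightarrow\sY^{\tor}(L_j),\qquad
((T,s),B)\longmapsto(T\oplus B,s).
\]
This map is a smooth surjection onto a torsion stratum, and its fibers are affine
spaces. It takes a generator $t*\delta h$ of $\sC(L_j)$ to the complex:
\[
((T,s),B)\longmapsto\int_{s(L_j)\subset N\subset T}t(N)\otimes h(T/N\oplus B).
\]
By Lemma \ref{l:torsion}(1) applied to $h$, this complex is generated by the
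complexes $(t*\delta t')\boxtimes\jmath^*h'$ with $t'\in\sS^{\tor}$ and
$h'\in\sS$.

Now pull back further along one of the maps $\zeta$. By Theorem \ref{t:coeff},
Proposition \ref{p:springer}(2) and (K3), the class of $\coeff_j^L(x)$ on
$\sZ^\circ_d\times W'$ has the form:
\[
\sum_{R\in\sR_d}R\boxtimes y_R|_{W'},\qquad y_R\in\bZ[\sP_\beta].
\]
Suppose that its Euler characteristics vanish. By Proposition \ref{p:springer}(1),
each $\chi_{y_R}$ vanishes on $W'$. By the choice of $W'$, each $y_R$ then
vanishes in $K_0(W)$.

This holds for all $\zeta$ and $\tau$. By Proposition \ref{p:springer}(3), (K2)
and (K1), the class of $\coeff_j^L(x)$ vanishes over $V_j$, as required.

\step Let $U'$ be a bounded open containing $U$ and, for every $j$, all sheaves
filtered with subquotients $L_0,\dots,L_{j-1},M''$ with $M''\in V_j'$. Suppose
$\chi_x|_{U'}=0$. By repeated use of (F2), the Euler characteristics of
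$\coeff_j^L(x)$ vanish over $V'_j$. By Step \ref{st:coeff} and Proposition
\ref{p:expansion}, $x$ vanishes in $K_0(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{it:nonvan}]
Choose $U$ so that $x$ is non-zero in $K_0(U)$. By Proposition \ref{p:expansion},
some $\coeff_j^L(x)$ has non-zero class over $V_j$. By Step \ref{st:coeff} above,
it has a non-zero Euler characteristic at some point over $V_j'$.
\end{proof}

\subsection{Proof of Theorem \ref{it:main}}

For a bounded open $U$, let $\Irr_U$ be the finite set of components of
$\Nilp_\alpha$ that meet $T^*U$. By Proposition \ref{p:triang}, the cycles
$\CC(F_Z)|_U$ for $Z\in\Irr_U$ are unitriangular with respect to $\Irr_U$. So they
form a basis of the group of cycles on $\Nilp_\alpha$ over $U$.

\step\label{st:all} Let $F\in\sP_\alpha$ have support meeting $U$, and take $U'$
from Theorem \ref{t:detect}. There are integers $c_Z$ such that:
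\[
x=F-\sum_{Z\in\Irr_{U'}}c_ZF_Z
\]
has zero characteristic cycle over $U'$. Then $\chi_x|_{U'}=0$, so $x$ vanishes in
$K_0(U)$. This forces $F=F_Z$ for some $Z\in\Irr_{U'}$.

Thus the injection $Z\mapsto F_Z$ is surjective, and at most $|\Irr_{U'}|$
elements of $\sP_\alpha$ have support meeting $U$. This proves (1) and (2).

\step By (2), the map in (3) is well defined. Suppose that a formal sum $x$ has
$\CC(x)=0$. Discarding the terms that vanish on $U'$ leaves a finite sum to which
Theorem \ref{t:detect} applies. So $x$ has no term with support meeting $U$. As
$U$ is arbitrary, $x=0$.

\step Let $c$ be a cycle. For each bounded open $V$, choose
$x_V\in\bZ[\sP_\alpha]$ with $\CC(x_V)=c$ over $V$. By Theorem \ref{t:detect}, the
class of $x_V$ in $K_0(U)$ is independent of $V$ once $V\supset U'$. So the
coefficients of the $x_V$ stabilize, and the limit has characteristic cycle
$c$.\qed

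\subsection{Proof of Theorem \ref{it:gen}}

\subsubsection{}

By Theorem \ref{it:main}, every constituent of $E_Z$ is of the form $F_{Z'}$. By
Proposition \ref{p:triang}, $F_Z$ occurs once, and every other $F_{Z'}$ that
occurs has $Z'>Z$. On $U$, the finitely many non-zero $F_Z|_U$ form a basis of the
split Grothendieck group over $\bZ[v^{\pm1}]$. The corresponding $E_Z|_U$ are
related to this basis by a triangular matrix with powers of $v$ on the diagonal.
This proves (1).

\subsubsection{}

If $Z$ meets $T^*\Bun_\alpha$, then $F_Z$ is non-zero on $\Bun_\alpha$, since
$Z\subset\SS(F_Z)$. For the converse, repeat Step \ref{st:all} of the previous
proof with $U$ and $U'$ contained in $\Bun_\alpha$.

Finally, suppose that $Z$ meets $T^*\Bun_\alpha$. At its generic point, each
non-zero $\ker\theta^k/\ker\theta^{k-1}$ embeds in a twist of the vector bundle
$M$, so it has positive rank. By Lemma \ref{l:const}, the complex $E_Z$ is, on
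bounded opens, a summand of a product of constant sheaves of rank one classes.
Hence $F_Z$ is a constituent of such a product. This proves (2).\qed

\end{document}
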